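\documentclass[12pt,reqno]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amssymb,amsmath,hyperref}

\newtheorem{theorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\bS}{\overline{\Sigma}}

\begin{document}

\title[A complete invariant of hyperbolic fibered knots]{A complete invariant of
hyperbolic fibered knots from braided tensor algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{{\em Key words and phrases:} Fibered knots, braids, $R$-matrices, braided Hopf
algebras, Nichols algebras, pseudo-Anosov flows, linking numbers, homoclinic orbits.}

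\begin{abstract}
A braided tensor algebra of diagonal type with a scaling automorphism carries an
infinite-dimensional $R$-matrix, due to Garoufalidis and Kashaev. The state-sums of this
algebra give power series invariants of closed braids and of fibered knots. We prove
that these series determine a hyperbolic fibered knot up to its orientation, and a
pseudo-Anosov braid up to conjugacy and reversal. We first show that the series
determine the linking numbers of the closed orbits of the pseudo-Anosov flow, and then
that these linking numbers determine the flow.
\end{abstract}

\maketitle

{\footnotesize
\tableofcontents
}

\section{Introduction}

A solution of the Yang--Baxter equation gives representations of the braid groups and,
after taking traces, invariants of knots~\cite{Jo,RT}. It is a basic question how much of
a knot survives in these traces. For quantum groups some information is lost. The colored
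Jones polynomials agree on mutants~\cite{MT}. The invariants of all simple Lie algebras
agree on a knot and its reverse, and hence on certain pairs of distinct satellite
knots~\cite{Ku}. A complete family is available from finite groups: Biswas and
Singh~\cite{BS}, using a profinite rigidity theorem of Xu, showed that the coloring
polynomials of all finite groups determine an oriented knot. Those invariants have no
deformation parameters and record the finite quotients of the knot group.

Garoufalidis and Kashaev~\cite{GK} attached an $R$-matrix to every braided Hopf algebra
with an automorphism, with the aim of going beyond quantum groups. Their simplest input
is the tensor algebra of a rank $r$ braided vector space of diagonal type. As it is
infinite-dimensional, they pass to finite-dimensional quotients and submodules, and obtain
the ADO, the colored Jones and the new $V_n$-polynomials. The last are very strong, but
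$V_1,\dots,V_4$ already agree on some pairs of knots with $12$ crossings~\cite{GL}.

In this paper we keep the whole tensor algebra. It gives a power series $Z^{r}$ whose
coefficients are Laurent polynomials in the braiding parameters. For a braid, $Z^r$ is the
graded trace of the $R$-matrix representation. For a fibered knot, it is a state-sum of the
same algebra along the monodromy. If the knot is the closure of a positive braid, this
equals the $R$-matrix state-sum of the long knot. Our main result is the following.

\begin{theorem}
\label{thm.main}
{\rm (a)} Two hyperbolic fibered knots in $S^3$ have the same series $Z^r$ for all $r$ if
and only if they are isotopic as unoriented knots.
\newline
{\rm (b)} Two pseudo-Anosov braids have the same series $Z^r$ for all $r$ if and only if
one is conjugate to the other, or to the other read backwards.
\end{theorem}

In particular, among hyperbolic fibered knots the series detect chirality and every
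mutation that changes the knot. The proof recovers the knot in the following steps:
\begin{equation}
\label{steps}
\{\text{Series } Z^r\}
\rightarrow
\Bigg\{\begin{matrix}\text{Linking numbers}\\ \text{of closed orbits}\end{matrix}\Bigg\}
\rightarrow
\Bigg\{\begin{matrix}\text{Coordinates of}\\ \text{homoclinic orbits}\end{matrix}\Bigg\}
\rightarrow
\Bigg\{\begin{matrix}\text{Knots}\\ \text{and braids}\end{matrix}\Bigg\}
\end{equation}
Definitions and precise statements are in Section~\ref{sec.def}. Section~\ref{sec.state}
identifies the state-sums with signed counts of links of closed orbits, and
Section~\ref{sec.pA} collects the dynamics that we need. The first arrow
of~\eqref{steps} is constructed in Section~\ref{sec.decode}, where the difficulty is to
exclude cancellations. The other two arrows are constructed in Section~\ref{sec.rigid}.
They give a rigidity theorem with no quantum algebra in its statement: \emph{the periods
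and the pairwise linking numbers of the closed orbits of its monodromy flow determine a
hyperbolic fibered knot, up to orientation.}

A few remarks put these results in context.

\noindent 1.
The count of closed orbits in Section~\ref{sub.flows}, and the proof of its invariance by
bifurcations, follow Taubes~\cite{Ta} and Ionel--Parker~\cite{IP}. Skein-valued counts for
fibered knots appear in work of Chauhan--Ekholm--Longhi~\cite{CEL} and Park~\cite{Pa}. Park
uses knot holders to identify his count with the Gukov--Manolescu series~\cite{GM} for
closures of homogeneous braids. This is the closest earlier work, and
Section~\ref{sec.state} is a higher rank counterpart of part of it. Related ideas occur
in~\cite{JZ,KSS}. The new contribution here is completeness.

\noindent 2.
Simon~\cite{Si} studied how linking numbers separate the closed orbits of one flow, the
modular flow. Gropper--Ueki--Wang~\cite{GUW} recover branched covers of $S^3$ from Galois
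groups attached to an infinite link. We compare two flows using abelian data only, and we
make no use of profinite rigidity.

\noindent 3.
For braids, the tensor algebras can be replaced by the Nichols algebras of symmetric Cartan
type, which have a single braiding parameter; see Corollary~\ref{cor.KM}.

\noindent 4.
We use all ranks $r$, and we do not treat reducible monodromies or knots that are not
fibered. We do not know whether the series of a knot are determined by finite-dimensional
Nichols algebras, or by Vassiliev invariants. So we make no claim about the completeness
of those families.

\section{From $R$-matrices to series invariants}
\label{sec.def}

This section defines the series and states the theorems proved in the rest of the paper.

\subsection{The tensor algebra and its $R$-matrix}
\label{sub.tensor}

Fix $r\ge1$. Let $V$ be the free module over $\Z[q_{ij}^{\pm1},t_i^{\pm1}]$ with basis
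$x_1,\dots,x_r$ and braiding $\tau(x_i\otimes x_j)=q_{ij}\,x_j\otimes x_i$. Until
Section~\ref{sec.examples} we put $q_{ii}=1$, since this specialization is enough for
completeness. Let $H=T(V)$ be the braided Hopf algebra in which the $x_i$ are primitive,
and let $\phi_t$ be its automorphism $x_i\mapsto t_ix_i$. In the basis of words, the
structure maps are as follows.
\begin{itemize}
\item The product $\nabla$ concatenates words.
\item The iterated coproduct is the sum over all ways of distributing the letters among the
factors. A letter crosses over those letters on its right that go to an earlier factor.
\item The antipode $S$ reverses a word of length $k$ by a positive half twist, and
multiplies it by $(-1)^k$.
\end{itemize}
A crossing of sign $\pm1$ in which $x_i$ passes over $x_j$ contributes $q_{ij}^{\pm1}$.

By~\cite[Thms.~3.5, 3.6]{GK}, the map
$\delta_L=(\nabla\otimes\id)(\id\otimes\tau)(\id\otimes\id\otimes S\phi_t)\Delta^{(2)}$ is a
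left coaction, and $\rho=(\nabla\otimes\id)(\id\otimes\tau)(\delta_L\otimes\phi_t)$
satisfies the Yang--Baxter equation. The identity
$S^{-1}\nabla=\nabla\tau^{-1}(S^{-1}\otimes S^{-1})$ gives
$\nabla\tau^{-1}(\id\otimes S^{-1})\Delta=\eta\epsilon$, and therefore
\[
\rho^{-1}=(\id\otimes\phi_t^{-1})\,\tau^{-1}(\nabla\tau^{-1}\otimes\id)
(\id\otimes S^{-1}\otimes\id)(\id\otimes\delta_L).
\]
Writing $\Delta^{(2)}a=a_1\otimes a_2\otimes a_3$, these formulas read
\begin{align}
\label{R+}
\rho(a\otimes b)&=a_1\cdot S\phi_t(a_3)\cdot\phi_t(b)\otimes a_2,\\
\label{R-}
\rho^{-1}(a\otimes b)&=b_2\otimes b_3\cdot S^{-1}\phi_t^{-1}(b_1)\cdot\phi_t^{-1}(a).
\end{align}
Here two factors that change their order are exchanged once, by $\tau$ in~\eqref{R+} and by
$\tau^{-1}$ in~\eqref{R-}. We write $\rho(\beta)$ for the action of a braid $\beta\in B_n$
on $H^{\otimes n}$.

\subsection{Braided pairs and their flows}
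\label{sub.flows}

A \emph{braided pair} $(K,J)$ consists of an oriented fibered knot $K\subset S^3$ and an
oriented link $J$, possibly empty, that is positively transverse to the fibers of $K$. The
exterior $M$ of $K\cup J$ has a fibration $\pi\colon M\to\R/\Z$ in the class
$\lk(\cdot,K)$, unique up to isotopy~\cite{BL}. Its fiber is denoted by $\Sigma$. The
\emph{period} of a $1$-cycle $\gamma$ in $M$ is $|\gamma|=\lk(\gamma,K)$.

Two pairs are \emph{equivalent} if an orientation preserving homeomorphism of $S^3$ takes
$K$ to $K'$ and $J$ to $J'$ with their orientations. The \emph{reverse} of $(K,J)$ is
$(-K,-J)$. A pair is \emph{hyperbolic} if the interior of $M$ is. By Thurston's
theorem~\cite{Th} this holds exactly when the monodromy is pseudo-Anosov.

A fibered knot gives the pair $(K,\emptyset)$. A braid $\beta$ gives the pair
$(A,\hat\beta)$, where $A$ is the axis of the closure $\hat\beta$. Two braids are conjugate
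if and only if their pairs are equivalent~\cite{Mo}, and reversing the pair amounts to
reading the braid backwards.

A smooth vector field $X$ on $M$ is \emph{admissible} if $d\pi(X)=1$ and $X$ points into
$M$ along $\partial M$. Its return map embeds $\Sigma$ in the interior of $\Sigma$. We call
$X$ \emph{$N$-generic} if its closed orbits of period at most $N$ are hyperbolic. Such an
orbit is a \emph{node} (a sink or a source), or a \emph{positive} or \emph{negative saddle},
according to the sign of its multipliers. The local stable manifold of a negative saddle
$\gamma$ is a M\"obius band. Let $\gamma^{(2)}$ be the curve on it that runs twice along
$\gamma$. Put
\begin{equation}
\label{euler}
E(X)=\prod_{\text{nodes}}(1-\gamma)\prod_{\substack{\text{positive}\\ \text{saddles}}}
\frac1{1-\gamma}\prod_{\substack{\text{negative}\\ \text{saddles}}}
\frac{1-\gamma}{1-\gamma^{(2)}}\,.
\end{equation}
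We expand this product up to total period $N$ and read each monomial as an oriented link.
A power of a curve means parallel copies of it on the local stable manifold, close to the
orbit. To a link $L$ with components $L_1,\dots,L_m$ we assign the weight
\begin{equation}
\label{weight}
w(L)=\sum_{c}\ \prod_{a}y_{c(a)}^{|L_a|}\,t_{c(a)}^{\lk(L_a,J)}
\prod_{a\ne b}q_{c(a)c(b)}^{\lk(L_a,L_b)},
\end{equation}
where $y_1,\dots,y_r$ are new variables and the sum is over all colorings
$c\colon\{1,\dots,m\}\to\{1,\dots,r\}$.

\subsection{Statement of the results}

\begin{theorem}
\label{thm.inv}
Up to total period $N$, the formal sum $E(X)$ of isotopy classes of links in $M$ does not
depend on the $N$-generic admissible field $X$. Hence the equation
\[
(1-y_1-\dots-y_r)\,Z^r_{K,J}=w(E(X))
\]
defines an invariant $Z^r_{K,J}\in\Z[q_{ij}^{\pm1},t_i^{\pm1}][[y_1,\dots,y_r]]$ of braided
pairs.
\end{theorem}

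Lemma~\ref{lem.state} below writes this series as a state-sum of $H$. In two cases the
state-sum is that of the $R$-matrix on a braid diagram.

\begin{theorem}
\label{thm.R}
{\rm (a)} For every $\beta\in B_n$ we have
$Z^r_{A,\hat\beta}=\Tr_{H^{\otimes n}}\big(\phi_y^{\otimes n}\rho(\beta)\big)$.
\newline
{\rm (b)} If $\beta$ is positive and its closure is a knot $K$, then
\[
Z^r_{K,\emptyset}\big|_{y=t}=\sum_v\big\langle(1\otimes v)^*,\rho(\beta)(1\otimes v)\big\rangle ,
\]
where $v$ runs over the $(n-1)$-tuples of words. The sum converges $t$-adically.
\end{theorem}

The complement of a hyperbolic pair carries the suspension flow of its pseudo-Anosov
monodromy. A closed orbit of this flow is \emph{regular} if it does not pass through a
singularity of the invariant foliations. All but finitely many closed orbits are regular.

\begin{definition}
A \emph{matching} of two hyperbolic pairs $(K,J)$ and $(K',J')$ is a bijection
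$\Psi\colon\cD\to\cD'$ between cofinite sets of regular orbits such that
\[
|\Psi\gamma|=|\gamma|,\qquad\lk(\Psi\gamma,J')=\lk(\gamma,J),\qquad
\lk(\Psi\gamma,\Psi\delta)=\lk(\gamma,\delta)\quad(\gamma\ne\delta).
\]
\end{definition}

\begin{theorem}
\label{thm.decode}
A hyperbolic pair and its reverse have the same series. Two hyperbolic pairs with the same
series $Z^r$ for all $r$ admit a matching.
\end{theorem}

\begin{theorem}
\label{thm.rigid}
If two hyperbolic pairs admit a matching, then one is equivalent to the other or to its
reverse.
\end{theorem}

Thus the series classify hyperbolic braided pairs up to reversal. Theorem~\ref{thm.main}
consists of the cases $J=\emptyset$ and $K=A$.

\section{From flows to state-sums}
\label{sec.state}

\subsection{Proof of Theorem~\ref{thm.inv}}

Admissible fields form a convex set, so two $N$-generic ones are joined by a path. We apply
the genericity theorem for one-parameter families of diffeomorphisms~\cite{Br,NPT} to the
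return maps. After a small perturbation of the path, hyperbolicity of the orbits of period
at most $N$ fails at finitely many parameters. At each of them one orbit undergoes a
nonresonant Hopf, a saddle-node or a period doubling bifurcation. Between these parameters
the orbits move by an isotopy and keep their types.

A Hopf bifurcation exchanges a sink and a source and creates no orbit of period at most $N$.
It does not change~\eqref{euler}.

A saddle-node bifurcation creates a node and a positive saddle that bound a thin annulus in
the center manifold. The two eigendirections give the same framing, so the node is one more
parallel copy of the saddle. Their factors $1-\gamma$ and $(1-\gamma)^{-1}$ cancel.

In a period doubling, an orbit $\gamma$ is a node on one side and a negative saddle on the
other. An orbit $\delta$ of twice the period exists on one side. By the invariance of the
fixed point index, $\delta$ is a node if it accompanies the negative saddle, and a positive
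saddle if it accompanies the node. It lies on the center manifold, which is a M\"obius band.
So $\delta$, $\gamma^{(2)}$ and their parallel copies are regular fibers of one Seifert
fibration of a tube around $\gamma$, and we may put $\delta=\gamma^{(2)}$. The required
identities are then
\[
1-\gamma=\frac{1-\gamma}{1-\gamma^{(2)}}\,(1-\delta),\qquad
(1-\gamma)\,\frac1{1-\delta}=\frac{1-\gamma}{1-\gamma^{(2)}}\,.
\]
\qed

\subsection{State-sums}

Decompose $\Sigma$ into a disk $\Sigma_0$ and rectangles $\Sigma_1,\dots,\Sigma_k$ attached
to it along their horizontal sides. We call an admissible field with return map $g$
\emph{fitted} if the following hold.
\begin{itemize}
\item $g$ maps $\Sigma_0$ into itself with a single periodic point. This point is a sink,
and its orbit is a meridian of $K$ split from $J$ and from the other closed orbits.
\item For $j,l\ge1$, the set $\Sigma_j\cap g^{-1}\Sigma_l$ is a finite union of horizontal
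\emph{strips}. Each is mapped affinely onto a vertical strip of $\Sigma_l$, with the
vertical direction expanded and the horizontal direction contracted.
\end{itemize}
A strip is \emph{negative} if $g$ turns it upside down. The closed orbits other than the
sink are saddles, and they correspond to the periodic sequences of strips.

A \emph{state} places a word in $x_1,\dots,x_r$ on each rectangle and assigns each letter to
a strip of its rectangle, subject to one condition. Go through the images of the strips in
$\Sigma_l$ from left to right, and write down the letters assigned to each, in the original
order, or in the opposite order if the strip is negative. The result must be the word on
$\Sigma_l$. The \emph{sign} of the state is $-1$ to the number of letters assigned to
negative strips.

\begin{lemma}
\label{lem.state}
For a fitted field, the states are in sign preserving bijection with the colored monomials
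of $E(X)$ that do not contain the sink. Hence $Z^r_{K,J}$ is the sum over all states of the
sign times the corresponding term of~\eqref{weight}.
\end{lemma}

\begin{proof}
A state permutes the positions of its letters and preserves their colors. So each position
follows a periodic sequence of strips and determines a periodic point of $g$. If two
positions in one word determine different points, then they are ordered as the abscissae of
these points. To see this, go back in time until their sequences of strips first differ.
The positions over one periodic point therefore form an interval, whose length $k_\gamma$
depends only on the orbit $\gamma$.

The first return map of this interval is monotone. It is the identity for a positive saddle,
and it reverses the order for a negative saddle. Its cycles are thus the components of
$\gamma^{k_\gamma}$ in the first case. In the second case they are the components of
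$\gamma^e(\gamma^{(2)})^j$, where $k_\gamma=2j+e$ with $e\in\{0,1\}$, and they contribute
$(-1)^e$ to the sign. Conversely, every finitely supported family $(k_\gamma)$ with a
coloring of the cycles comes from exactly one state. Finally, the sink contributes the
factor $1-\sum y_i$ to $w(E(X))$, because it is split from everything except $K$.
\end{proof}

\begin{remark}
Smale's fitting procedure~\cite{Sm}, applied to a monodromy that is the identity near $K$,
gives a fitted field for every pair. Its strips form a knot holder in the sense
of~\cite{BW}. The state-sum reads this knot holder as a diagram in $H$: splittings are
coproducts, branch lines are products, half twists are antipodes and crossings are
braidings. The proofs use only the explicit fitted fields constructed next.
\end{remark}

\subsection{Proof of Theorem~\ref{thm.R}(a)}

Place punctures $z_1,\dots,z_n$ on a horizontal line in the plane. A motion of points gives
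a braid diagram by projection to this line, with the point of larger ordinate passing over.
For $\Sigma$ we take a horizontal base below the punctures together with $n$ arches. The
$j$-th arch rises from the base on the left of $z_j$, passes above $z_j$, and descends on
its right. Let $\Sigma_j$ be a rectangle in the rising part of this arch, and let $\Sigma_0$
be the rest of $\Sigma$, which is a disk.

For the generator $\sigma_j$, choose strips $a_1,a_2,a_3$ in $\Sigma_j$, numbered upwards,
and one strip $b$ in $\Sigma_{j+1}$. Move them as follows, dragging the arches along.
\begin{enumerate}
\item Squeeze and shear $\Sigma_j$ until $a_1,a_2,a_3$ stand side by side in this order,
and stretch all strips to full height.
\item Slide $a_3$ along its arch above $z_j$. It makes a clockwise half turn.
\item Move $a_3,b,z_{j+1}$ together to the left, passing below $z_j$ and $a_2$.
\end{enumerate}
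The final order is $a_1,a_3,b,z_{j+1},a_2,z_j$. We put the first three strips in $\Sigma_j$
and $a_2$ in $\Sigma_{j+1}$. The $j$-th arch now runs along the arches $j$ and $j+1$ and then
backwards along the arch $j$, and the $(j+1)$-st arch runs along the arch $j$. This is
Artin's action of $\sigma_j$, and the parts of $\Sigma$ outside the strips can be placed in
$\Sigma_0$.

For $\sigma_j^{-1}$, choose one strip $a$ in $\Sigma_j$ and strips $b_1,b_2,b_3$ in
$\Sigma_{j+1}$. Put the latter side by side as in (1). Translate $b_3$ above $z_{j+1}$ to its
right. Move $b_1$ to the right below $b_2,z_{j+1},b_3$, with a counterclockwise half turn.
Then move $a,z_j$ to the right below all of these. The final order is
$b_2,z_{j+1},b_3,b_1,a,z_j$, and the arches are moved by Artin's action of $\sigma_j^{-1}$.

In both cases every other rectangle has one strip, which is stretched across it. We arrange
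that $\Sigma_0$ contracts to a fixed point at the left end of the base. Composing these
motions along a word for $\beta$ gives a fitted field for $(A,\hat\beta)$.

Now follow a configuration of points in the strips. In step (1) a point crosses over exactly
those points on its right that lie in a lower strip. This is the rule for $\Delta^{(2)}$.
Step (2) is the half twist of $S$, whose sign is the sign of the state. Step (3) gives the
braidings in~\eqref{R+}. The only strips that pass below a puncture are $a_3$ and $b$. Each
does so once, at a positive crossing, which accounts for the two factors $\phi_t$. In the same
way the motion for $\sigma_j^{-1}$ reproduces~\eqref{R-}.

It follows that the diagonal terms in the expansion of $\rho(\beta)$ are the states. To draw
the link of a state, put each letter at its periodic point, displacing the letters over one
point slightly in the horizontal, that is stable, direction. The crossings of this link are
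those of the corresponding term. Their product is the factor
$\prod t^{\lk}\prod q^{\lk}$ of~\eqref{weight}, and $\phi_y^{\otimes n}$ supplies the powers of
$y$. Lemma~\ref{lem.state} finishes the proof.
\qed

\subsection{Proof of Theorem~\ref{thm.R}(b)}

Consider the fitted field just constructed on the exterior $M$ of $A\cup K$. The right hand
side is the sum, at $y=1$, over the states whose word on $\Sigma_1$ is empty. So it is
obtained from the product~\eqref{euler} over the set $\mathcal S$ of saddles that miss the
rectangle $\Sigma_1\subset\pi^{-1}(0)$.

For $\gamma\in\mathcal S$, the number $\lk(\gamma,K)$ counts the passages of $\gamma$ through
strips of type $a_3$ or $b$. An orbit with no such passage never moves to the left, so it
stays in one rectangle $\Sigma_j$. This is impossible for $j\ge2$, because $\sigma_{j-1}$
occurs in $\beta$. Thus every cycle of strips that misses $\Sigma_1$ has positive weight.
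There are finitely many strips, so $\lk(\gamma,K)\ge c\,\lk(\gamma,A)$ for some $c>0$. This
proves convergence. It remains to find an admissible field for $(K,\emptyset)$ whose closed
orbits are those of $\mathcal S$ and a sink that is a split meridian.

The disk $\Sigma_0$ sweeps out a solid torus. Thicken it to a solid torus $W_0$ which the
flow enters along its frontier, and which contains the annulus in $\partial M$ swept out by
the left end of the base. This annulus is a meridian of $A$ and a longitude of $W_0$. Attach
a $2$-handle to $M$ along it, inside the neighborhood of $A$. The result is the exterior of
$K$ minus a ball. Now remove a thin slab just above $\Sigma_1$. The slab joins this ball to
the neighborhood of $K$, so what remains is an exterior $M_1$ of $K$.

Let $W\subset M_1$ be the union of $W_0$, the $2$-handle, and a thin slab just below
$\Sigma_1$. The first two form a ball and the third is a $1$-handle. Thus $W$ is a solid
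torus whose core is parallel to the boundary circle of $\Sigma$ around $z_1$, a meridian of
$K$. The flow enters $W$ along its frontier, and it enters $M_1$ along
$\partial M_1\setminus W$. After rounding corners, change the field inside $W$ so that it
points inwards on all of $\partial W$ and the positively oriented core attracts $W$. The new
field $X$ has the required closed orbits.

To make $X$ admissible we use the cross section argument of~\cite{Fr1}. Let $\theta$ be a
closed $1$-form in the class $\lk(\cdot,K)$. An invariant probability measure is supported on
the sink and on the suspended subshift, where the measures on closed orbits are dense among
the ergodic ones. By the inequality above, $\theta(X)$ has positive integral for every such
measure. After averaging $\theta$ over a long time we have $\theta(X)>0$, and we rescale $X$
so that $\theta(X)=1$. On $\partial M_1$ write $\theta=\theta_0+d\psi$ with $\theta_0$
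nonsingular and $\psi<0$. Moving each boundary point forward for the time $-\psi$ gives a
parallel torus on which $\theta$ is nonsingular. On the exterior bounded by this torus,
$\theta$ defines a fibration for which $X$ is admissible.
\qed

\section{Closed orbits of pseudo-Anosov flows}
\label{sec.pA}

Throughout this section $(K,J)$ is a hyperbolic pair. Let $f$ be its pseudo-Anosov monodromy,
acting on the closed surface $\bS$ in which the boundary circles of $\Sigma$ are collapsed to
\emph{punctures}. The punctures and the singularities are the \emph{special} points. Elsewhere
$\bS$ has positively oriented flat charts $(u,s)$ in which $f$ has derivative
$\pm\operatorname{diag}(\lambda,\lambda^{-1})$ with $\lambda>1$. We normalize the total area
to $1$.

We use the following standard facts~\cite{FLP,Bo}. The stable and the unstable leaf of a
periodic point that is not special are dense, and contain no other periodic point. The points
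of least period $n$ become equidistributed for the area as $n\to\infty$. We identify an orbit
$\delta$ of the flow with an orbit of $f$, and write $N_Q(\delta)$ for the number of its points
in a set $Q\subset\bS$.

\subsection{Linking numbers count visits}

The next two lemmas are a form of Fried's construction of transverse pairs of
pants~\cite{Fr2}. Let $[x]_m$ denote the flow line of length $m$ starting at $x$.

\begin{lemma}
\label{lem.pants}
Let $x,y,z,z'$ be points that are not special, with
\[
f^mx=x,\qquad f^ny=y,\qquad f^mz=z',\qquad f^nz'=z.
\]
Let $\alpha_1$ and $\alpha_2$ be paths from $x$ to $z$ and from $y$ to $z'$, with no periodic
points in their interiors. Suppose that the loop
$\ell=\alpha_1\,(f^n\alpha_2)^{-1}\,\alpha_2\,(f^m\alpha_1)^{-1}$ lies in a flat chart, and put
$c=[z]_{m+n}-[x]_m-[y]_n$. Then every regular orbit $\delta$ that misses $x,y,z$ satisfies
\[
\lk(c,\delta)=-\sum_{v\in\delta}\operatorname{wind}(\ell,v),
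\]
where the winding number is taken in the chart and is zero outside it.
\end{lemma}

\begin{proof}
The bands swept out by $\alpha_1$ in time $m$ and by $\alpha_2$ in time $n$ miss $\delta$, and
their total boundary is $c+\ell$. Hence $\lk(c,\delta)=-\lk(\ell,\delta)$. Compute the last
number with the $2$-chain that $\ell$ bounds in the chart.
\end{proof}

\begin{lemma}
\label{lem.Q}
Fix a cofinite set $\cD$ of regular orbits and a countable invariant set of nonperiodic
points. Every point that is not special lies in the interior of arbitrarily small disks $Q$,
with boundary disjoint from the countable set, that have the following property. There is an
integer combination $c_Q$ of orbits in $\cD$ such that $\lk(c_Q,\delta)=N_Q(\delta)$ for all
regular orbits $\delta$, apart from at most three in $\cD$.
\end{lemma}

\begin{proof}
Choose a small flat rectangle around the point, with opposite corners $x,y$ on orbits in
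$\cD$. Let $m,n$ be large even multiples of their periods. Near the stable segment through
$x$, the map $f^m$ is the affine map that fixes $x$ and has derivative
$\operatorname{diag}(\lambda^m,\lambda^{-m})$. The same holds for $f^n$ and $y$. The
composition of these affine maps has a fixed point $z$. As $m,n\to\infty$, the points $z$ and
$z'=f^mz$ converge to the other two corners. Those are not periodic, so the orbit of $z$
eventually belongs to $\cD$. Take for $\alpha_1,\alpha_2$ the straight segments, bent slightly
to avoid the periodic points and the given countable set. Then $\ell$ bounds a disk $Q$ close
to the rectangle, and $c_Q=\pm c$.
\end{proof}

Let $P_n$ be the number of points of least period $n$. Fix once and for all a linear extension
$\operatorname{Lim}$ of the limit to all real sequences. The \emph{action} of a combination $c$
of regular orbits is its average linking number (compare~\cite{Ar}),
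\[
\cA(c)=\operatorname*{Lim}_{n\to\infty}\ \frac1{P_n}\sum_{|\delta|=n}\lk(c,\delta).
\]
A matching preserves the action. By equidistribution, the cycle $c$ of
Lemma~\ref{lem.pants}, with piecewise smooth paths, satisfies
\begin{equation}
\label{area}
\cA(c)=-(\text{signed area enclosed by }\ell).
\end{equation}

\subsection{Homoclinic orbits}
\label{sub.homoclinic}

Fix a regular orbit $O$ of period $d$ and a point $o\in O$. In a flat chart centered at $o$ we
have $f^d(u,s)=(\mu u,s/\mu)$ with $\mu=\pm\lambda^d$. The coordinates $u$ and $s$ extend to arc
length parameters on the unstable and on the stable leaf of $o$.

A \emph{homoclinic orbit} is an orbit $p\ne O$ that converges to $O$ in both directions of
time. It is described by a triple $(u,s,T)\in\R^\times\times\R^\times\times\Z$: the orbit
contains the point $u$ of the unstable leaf, and $f^T$ maps it to the point $s$ of the stable
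leaf. The triple is unique up to
\begin{equation}
\label{triple}
(u,s,T)\sim(u/\mu,s,T+d)\sim(u,s/\mu,T+d).
\end{equation}
Let $\hat p$ be the loop that goes from $o$ to $u$ along the unstable leaf, flows for the time
$T$, and returns to $o$ along the stable leaf. It meets no closed orbit except $O$. In the
complement of any other closed orbits, its homology class is well defined modulo $O$.

Take homoclinic orbits $p_i=(u_i,s_i,T_i)$, indexed by $i\in\Z/m$, with $u_i,s_i$ small. For
all large $k_1,\dots,k_m$, hyperbolic shadowing gives a unique closed orbit
\[
\delta(p_1,k_1;\dots;p_m,k_m)
\]
that follows $p_1$ from $s=0$, $u=u_1$ to $u=0$, $s=s_1$, then makes $k_1$ turns near $O$, then
follows $p_2$, and so on cyclically. Its period is $\sum(T_i+k_id)$. As all $k_i\to\infty$, its
points $(u,s)$ in the $i$-th passage near $o$ satisfy
\begin{equation}
\label{ei}
us=e_i\,(1+o(1)),\qquad e_i=s_i\,u_{i+1}\,\mu^{-k_i}.
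\end{equation}
The moves~\eqref{triple} shift the $k_i$ and preserve these formulas, so we use the notation
for arbitrary triples. We say that a sequence of closed orbits \emph{tends to}
$p_1+\dots+p_m$ if it has this form with all $k_i\to\infty$. In the complement of finitely many
closed orbits other than $O$, its members are eventually homologous to $\sum\hat p_i$ modulo $O$.

\begin{lemma}
\label{lem.gen}
Let $F\subset\bS\setminus O$ be a finite invariant set containing the special points, and let
$M_F\subset S^3$ be the mapping torus of $f$ on $\bS\setminus F$. For any choice of thresholds
$k_p$, the orbits $\delta(p,k)$ with $k\ge k_p$ generate $H_1(M_F)$.
\end{lemma}

\begin{proof}
For large $k$ the class of $\delta(p,k+1)-\delta(p,k)$ is $O$. So the subgroup in question
contains $O$ and all $\hat p$. Long segments of the stable and unstable leaves through the
points of $O$ form a graph that cuts $\bS$ into disks, each containing at most one point of
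$F$. Hence $H_1(M_F)$ is generated by cycles in the union of this graph and the closed orbit
$O$. The part of such a cycle in the graph is a combination of paths that leave $O$ along an
unstable segment and return to $O$ along a stable one. Each of these paths, closed up along
$O$, is homologous to some $\hat p$ modulo $O$.
\end{proof}

For a regular orbit $\gamma\ne O$ and a cycle $\delta$ disjoint from it, define the \emph{defect}
\[
D(\gamma,\delta)=\lk(\gamma,\delta)-\frac{|\delta|}{d}\lk(\gamma,O),
\qquad D_p(\gamma)=D(\gamma,\hat p).
\]

\begin{lemma}
\label{lem.defect}
Let $\cD$ be a cofinite set of regular orbits that does not contain $O$.
\newline
(a) If $\delta_j$ tends to $\sum p_i$, then for each $\gamma\in\cD$ we have
$D(\gamma,\delta_j)=\sum D_{p_i}(\gamma)$ for large $j$.
\newline
(b) The functions $D_p$ on $\cD$ are linearly independent.
\newline
(c) If $|\delta_j|\to\infty$ and $D(\gamma,\delta_j)$ is bounded for each $\gamma\in\cD$, then
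a subsequence of $\delta_j$ tends to a nonempty sum of homoclinic orbits.
\end{lemma}

\begin{proof}
Part (a) holds because $D(\gamma,\cdot)$ is a homomorphism on the homology of the complement
of $\gamma$ that vanishes on $O$.

For (b), let $Q$ be a disk as in Lemma~\ref{lem.Q} that misses $O$ and has no homoclinic point
on its boundary. By (a), $D_p(c_Q)=\lim_k N_Q(\delta(p,k))=N_Q(p)$. The points of finitely many
homoclinic orbits accumulate only at $O$, so $Q$ can be chosen to contain any one of these
points and no other.

For (c), take $Q$ around $o$, and put $U=Q\cup fQ\cup\dots\cup f^{d-1}Q$. We choose $Q$ so small
that this union is disjoint and that every half-orbit which stays in $U$ converges to $O$. The
numbers
\[
D(c_Q,\delta_j)=N_Q(\delta_j)-|\delta_j|/d
\]
are bounded. So $\delta_j$ has a bounded number of points outside $U$, and it has at least
one. After passing to a subsequence, these points fall into $m\ge1$ groups of bounded duration,
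separated by times that tend to infinity, and the first point of the $i$-th group converges.
The orbit $p_i$ of the limit stays in $U$ at all large positive and negative times, and it is
not $O$. So it is homoclinic. By the uniqueness in shadowing, $\delta_j$ tends to $\sum p_i$.
\end{proof}

The coordinates of homoclinic orbits appear in the exponentially small terms of the action. An
analogous expansion of lengths is used for billiards in~\cite{BDKL}.

\begin{lemma}
\label{lem.action}
Let $p_1,\dots,p_m$ be distinct. There is a constant $a_0$ such that
$\delta=\delta(p_1,k_1;\dots;p_m,k_m)$ satisfies
\[
\cA(\delta)-\frac{|\delta|}{d}\cA(O)=a_0-\sum_ie_i\,(1+o(1))\qquad\text{as all }k_i\to\infty.
\]
\end{lemma}

\begin{proof}
Let $\delta^+$ be obtained from $\delta$ by increasing $k_i$ by one. Let $x=(u,s)$ be a point of
$\delta$ in the middle of the $i$-th passage. Up to factors $1+o(1)$ in each coordinate,
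$\delta^+$ has the points
\[
z'=(u/\mu,\,s),\qquad z=f^dz'=(u,\,s/\mu),
\]
and $f^{|\delta|}z=z'$. The orbits of $x$ and $z$ remain close to each other, and away from the
special points, during the time $|\delta|$. So $f^{|\delta|}$ maps the segment $xz$ to the
segment $xz'$. Apply Lemma~\ref{lem.pants} with $y=o$, and with paths arbitrarily close to the
segments $xz$ and $oz'$. The polygon $x\,z\,o\,z'$ has signed area
\[
\tfrac12\det(x,z-z')=-(1-\mu^{-1})\,us\,(1+o(1)).
\]
Equations~\eqref{area} and~\eqref{ei} give
\[
\cA(\delta^+)-\cA(\delta)-\cA(O)=(1-\mu^{-1})\,e_i\,(1+o(1)).
\]
These increments decrease geometrically, uniformly in the other indices. Hence the left hand
side of the lemma has a limit $a_0$. Summing the increments with
$(1-\mu^{-1})\sum_{j\ge0}\mu^{-j}=1$ gives the formula.
\end{proof}

\section{From the series to linking numbers}
\label{sec.decode}

This section proves Theorem~\ref{thm.decode}. For a general admissible field most of the
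product~\eqref{euler} may cancel. For the pseudo-Anosov flow it does not, because the sign of
a saddle is determined by its linking numbers with finitely many curves.

\subsection{The product of the pseudo-Anosov flow}

Near a special point with $p$ prongs there is a complex coordinate $\zeta$ with
$u^2-s^2=\operatorname{Re}\zeta^p$. In such coordinates $f$ is a rotation by a multiple of
$2\pi/p$, composed with a fixed time map of the gradient flow of $\operatorname{Re}\zeta^p$ for
the flat metric. In a very small disk we smooth the metric, keeping its rotational symmetry,
and replace the function by $\operatorname{Re}\zeta^p+\chi(|\zeta|)$. Here $\chi$ is
nondecreasing and constant outside the disk, and $\chi'(\varrho)-p\varrho^{p-1}$ has a single,
simple, positive zero, before which it is positive. At a puncture we remove a still smaller
disk. At an interior singularity, where $p\ge3$, we take $\chi(\varrho)=\varrho^2$ near $0$.

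The new gradient has $p$ saddles. It has a source at an interior singularity, and it points
into the surface along a boundary circle. We obtain an admissible field. For given $N$ and
small enough disks, an orbit of period at most $N$ that meets the modified region stays in
these coordinate neighborhoods, so it consists of critical points. Therefore $E(X)$ is a product
of factors $1-x$, which we call \emph{fermions}, and $(1-x)^{-1}$, which we call \emph{bosons}:
\begin{itemize}
\item A positive regular orbit $\gamma$ gives the boson $\gamma$.
\item A negative regular orbit $\gamma$ gives the fermion $\gamma$ and the boson $\gamma^{(2)}$.
\item A singular orbit $C$, or a component $C$ of $K\cup J$, gives one or more bosons. They are
the parallel curves traced by the prongs on a torus around $C$, framed by that torus. A singular
orbit also gives the fermion $C$. We call all these factors \emph{special}.
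\end{itemize}
If the prongs of a singular orbit are not rotated, then $C$ is a parallel copy of its $p\ge3$
bosons, and we cancel it against one of them. After this, a fermion and a boson from the same
orbit have different periods.

Reversing the pair reverses all these curves and exchanges the stable and unstable directions,
which define the same framings and parallel prong curves. All linking numbers
in~\eqref{weight} are unchanged. This proves the first assertion of Theorem~\ref{thm.decode}.

\subsection{Twins}

Let $G_N$ be the complete graph with one vertex for each fermion, and infinitely many parallel
copies of each boson, of period at most $N$. Label a vertex $x$ by $(|x|,\lk(x,J))$ and an edge
by the linking number of its ends. A \emph{family} is either a single fermion, or the set of
all bosonic vertices that come from one closed orbit or one component of $K\cup J$. There are
finitely many families of each period.

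Two vertices of a labelled complete graph are \emph{twins} if they have the same label and are
joined to every third vertex by edges with equal labels. This is an equivalence relation, and
the vertices of a family are twins. The use of twins below is modelled on the theory of graph
homomorphism numbers~\cite{Lo}.

\begin{lemma}
\label{lem.twins}
(a) If $x$ and $x'$ come from different orbits or components, and $k\ne0$, then
$\lk(x,\delta)\ne k\lk(x',\delta)$ for infinitely many regular orbits $\delta$.
\newline
(b) For fixed $N_0$ and large $N$, the twin classes of $G_N$ of period at most $N_0$ are the
families.
\newline
(c) For large $N$, no fermion of $G_N$ is the twin of a boson.
\end{lemma}

\begin{proof}
Suppose that $x$ and $x'$ come from $C\ne C'$. Away from these curves,
$\lk(x,\cdot)-k\lk(x',\cdot)$ equals $m\lk(C,\cdot)-km'\lk(C',\cdot)$, where $m,m'$ are winding
numbers. A winding number can vanish only around $K$, so this is a nonzero cohomology class.
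Lemma~\ref{lem.gen} gives (a). Part (b) follows, since two families from the same orbit have
different periods.

For (c), take $N$ so large that $G_N$ contains all special families and that each of them is a
twin class. Suppose that a fermion $x$ and a boson $x'$ are twins. Then they are not special.
They have the same period, and the same linking numbers with the special bosons. Hence they
have the same linking numbers with $K$, with each component of $J$, and with each singular
orbit. So they are homologous in the complement of this link in $S^3$. The unstable direction
is a real line bundle on that complement. Its first Stiefel--Whitney class is nonzero on $x$,
which is a negative orbit. It is zero on $x'$, which is a positive orbit or the double of a
negative one. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm.decode}}

Let $\Gamma$ be a labelled complete graph on $\{1,\dots,m\}$. Let $n(\Gamma)$ be the number of
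monomials of $E(X)$ with a numbering of their components that realizes the labels of $\Gamma$,
each counted with the sign $(-1)^{\#\text{fermions}}$.

We claim that the series determine $n(\Gamma)$. Take the colors to be the pairs $(a,i)$ with
$1\le a\le m$ and $1\le i\le l$. Substitute $t_{(a,i)}=t_a$, and $q_{(a,i)(b,j)}=q_{ab}$ if $a<b$
and $1$ otherwise. After summing over $i$ in~\eqref{weight}, a component of period $n$ with first
color $a$ contributes the power sum $\mathsf p_{a,n}=\sum_iy_{(a,i)}^n$. The power sums with
$n\le l$ are algebraically independent. For $l\ge\sum n_a$, the coefficient of
$\prod_a\mathsf p_{a,n_a}$ in $w(E(X))$ is therefore well defined. It is a Laurent polynomial in
$t_a$ and $q_{ab}$ whose coefficients are the numbers $n(\Gamma)$ with periods $n_a$. This proves
the claim.

Now let two hyperbolic pairs have the same series, with graphs $G_N$ and $G'_N$. Take $N$ as in
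Lemma~\ref{lem.twins}(c) for both, so that every twin class is either fermionic or bosonic. Let
$c$ and $c'$ be the numbers of twin classes. Choose $k\ge3$ larger than the number of fermions in
either graph. Let $\Gamma\subset G_N$ consist of all fermions and of $k$ vertices from each bosonic
family. Two vertices of $\Gamma$ are twins in $\Gamma$ exactly when they are twins in $G_N$, so
$\Gamma$ has $c$ twin classes.

Consider any label preserving embedding of $\Gamma$ in $G_N$. Vertices whose images are twins are
themselves twins. So the $c$ classes of $\Gamma$ meet pairwise disjoint sets of classes of $G_N$.
It follows that each class goes into a single class, and that this is a bijection on classes. A
bosonic class of $\Gamma$ is too large to go into a fermionic class. Hence the bijection preserves
the set of bosonic classes, and therefore also the set of fermionic ones. All embeddings thus use
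the same number of fermions, and we conclude that $n(\Gamma)\ne0$.

By the claim, $\Gamma$ also embeds in $G'_N$, and the same argument gives $c\le c'$. By symmetry
$c=c'$. The embedding then induces a bijection of twin classes that takes bosonic classes to
bosonic ones. By symmetry again the numbers of bosonic classes agree, so fermionic classes go to
fermionic ones. This bijection preserves the vertex labels and the linking numbers between
distinct classes.

By Lemma~\ref{lem.twins}(b), for every $N_0$ we get such a bijection between the families of
period at most $N_0$. There are finitely many bijections for each $N_0$, so K\"onig's lemma gives
one between the sets of all families. It cannot pair a positive regular orbit with a double
$\gamma^{(2)}$. Indeed, the linking numbers of that orbit would then be twice those of a fermion,
contrary to Lemma~\ref{lem.twins}(a). Discard the doubles, and the finitely many families that are
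special or paired with a special one. What remains is a matching.
\qed

\section{From linking numbers to knots}
\label{sec.rigid}

This section proves Theorem~\ref{thm.rigid}. Let $\Psi\colon\cD\to\cD'$ be a matching. Fix
$O\in\cD$ and put $O'=\Psi O$. We use the notation of Section~\ref{sec.pA} for both pairs, with
primes for the second. The orbits $O$ and $O'$ have the same period $d$, and $\Psi$ preserves
defects and actions.

\subsection{The homoclinic orbits}

Let $p$ be homoclinic to $O$. For large $k$ the orbit $\delta(p,k)$ lies in $\cD$, and each defect
of $\Psi\delta(p,k)$ is eventually constant. By parts (c) and (a) of Lemma~\ref{lem.defect}, the
function $D_p\circ\Psi^{-1}$ is a nonempty sum of functions $D_{p'}$. The same holds with the two
pairs exchanged. Substitute one expansion into the other. By part (b), each sum has exactly one
term. We obtain a bijection $p\mapsto p'$ of homoclinic orbits with $D_p=D_{p'}\circ\Psi$.

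The same lemma now shows that if $\delta_j$ tends to $\sum p_i$, then every subsequence of
$\Psi\delta_j$ has a further subsequence that tends to $\sum p_i'$.

\subsection{Their coordinates}

In particular, $\Psi\delta(p,k)=\delta(p',k')$ for all large $k$. The periods agree, so
$T+kd=T'+k'd$. Using~\eqref{triple} we choose the triple of $p'$ with $T'=T$, and then $k'=k$.
Lemma~\ref{lem.action} shows that the ratio of $us\mu^{-k}$ and $u's'\mu'^{-k}$ tends to $1$.
Therefore
\begin{equation}
\label{us}
\mu'=\mu,\qquad u's'=us.
\end{equation}

Next let $p_1\ne p_2$ and let $k\to\infty$. Along a subsequence,
\[
\Psi\delta(p_1,k;p_2,2k)=\delta(p_1',k_1';p_2',k_2'),\qquad k_1',k_2'\to\infty,\quad k_1'+k_2'=3k.
\]
We have $e_2=o(e_1)$. So Equation~\eqref{us} and Lemma~\ref{lem.action} give
\[
e_1'e_2'=e_1e_2=o(e_1^2),\qquad e_1(1+o(1))=e_1'(1+o(1))+e_2'(1+o(1)).
\]
The smaller of $e_1',e_2'$ in absolute value is $o(e_1)$. Hence along a further subsequence
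$e_1'/e_1\to1$ or $e_2'/e_1\to1$. Each of these ratios stays in a fixed coset of the discrete group
$\mu^\Z\subset\R^\times$, so the convergent one is eventually equal to $1$. Modulo $\mu^\Z$ we
thus have $s_1u_2\equiv s_1'u_2'$ or $s_1u_2\equiv s_2'u_1'$. Dividing by $u_1s_1=u_1's_1'$, we get
\[
\frac{u_1'}{u_1}\equiv\frac{u_2'}{u_2}\qquad\text{or}\qquad\frac{s_1'}{u_1}\equiv\frac{s_2'}{u_2}
\pmod{\mu^\Z}.
\]

It follows that one of the functions $u'/u$ and $s'/u$ is constant modulo $\mu^\Z$ on the set of
homoclinic orbits. Indeed, suppose that the first takes different values at $p_1$ and $p_2$. Then
the second agrees at $p_1$ and $p_2$. At any other orbit the first function differs from one of
these two values, so the second takes the same value there.

Reversing the pair $(K',J')$ inverts $f'$ and reverses the orientation of the fiber. It keeps
$\Psi$ a matching, and it replaces $(u',s',T)$ by $(s',u',T)$. So we may assume that $u'/u$ is
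constant modulo $\mu^\Z$. Using~\eqref{triple} once more, we find $a\in\R^\times$ such that
\begin{equation}
\label{coords}
(u',s',T')=(au,\ s/a,\ T)\qquad\text{for every homoclinic orbit.}
\end{equation}

\subsection{The monodromy}

Define $h$ on the unstable leaf of $o$ by $u\mapsto au$, and on the stable leaf by $s\mapsto s/a$.
Since $\mu=\mu'$, both maps extend to the leaves of all points of $O$ so that $hf=f'h$.
By~\eqref{coords} they agree at the homoclinic points, and they map these bijectively onto the
homoclinic points of $O'$.

For two homoclinic points, consider the paths between them that consist of finitely many arcs of
these stable and unstable leaves. The leaves are dense, so any path can be approximated by such a
staircase. The infimum of their lengths therefore lies between the flat distance and twice the
flat distance. The map $h$ gives a bijection of these paths, and it multiplies the length of each
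arc by $|a|^{\pm1}$. So $h$ is bi-Lipschitz on the dense set of homoclinic points. It extends to a
homeomorphism
\[
h\colon\bS\to\bS{}',\qquad hf=f'h.
\]
By the uniqueness in shadowing, $h\delta(p,k)=\delta(p',k)=\Psi\delta(p,k)$ for each $p$ and all
large $k$.

\subsection{Proof of Theorem~\ref{thm.rigid}}

Let $F$ consist of the special points of $f$ and the preimages under $h$ of the special points of
$f'$. This set misses $O$. The mapping tori $M_F$ and $M'_{hF}$ are complements of links in $S^3$
that contain $K\cup J$ and $K'\cup J'$, respectively. The map $h$ induces a homeomorphism
$\Phi\colon M_F\to M'_{hF}$, of degree $\varepsilon=\pm1$. Call an orbit $\delta(p,k)\subset M_F$
\emph{good} if $\Phi$ and $\Psi$ agree on it.

For disjoint $1$-cycles $x,y$ in $M_F$ put
\[
b(x,y)=\lk(\Phi x,\Phi y)-\varepsilon\lk(x,y).
\]
If $x$ bounds a chain in $M_F$, both terms are $\varepsilon$ times the intersection number of that
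chain with $y$. So $b$ is a symmetric bilinear form on $H_1(M_F)$. Fix a good orbit $\gamma$. For
every other good orbit $\delta$ we have
\[
b(\gamma,\delta)=(1-\varepsilon)\lk(\gamma,\delta).
\]
By Lemma~\ref{lem.gen}, applied to $F\cup\gamma$, this equation holds for every
$\delta\in H_1(M_F\setminus\gamma)$. For a meridian of $\gamma$ the left hand side vanishes, so
$\varepsilon=1$. Then $b(\gamma,\cdot)=0$ for every good $\gamma$, and Lemma~\ref{lem.gen} gives
$b=0$. Thus $\Phi$ preserves the orientation and all linking numbers.

On the boundary of a tube around a component of a link, the meridian is the only slope that is
unlinked from every cycle outside the tube. Hence $\Phi$ maps meridians to meridians, and its
restriction to the link exterior extends to an orientation preserving homeomorphism of $S^3$ that
takes one link to the other. The classes $\lk(\cdot,K')$ and $\lk(\cdot,J')$ pull back to
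$\lk(\cdot,K)$ and $\lk(\cdot,J)$, because this holds on good orbits. Evaluating them on meridians
shows that the homeomorphism takes $K$ to $K'$ and $J$ to $J'$ with their orientations.
\qed

\section{Examples}
\label{sec.examples}

\subsection{Nichols algebras of Cartan type}

Let $(a_{ij})$ be a symmetric generalized Cartan matrix, and put $q_{ij}=q^{a_{ij}}$ for all $i,j$,
with $q$ an indeterminate. The Nichols algebra of this braiding is the positive part $U_q^+$ of the
quantum Kac--Moody algebra. It is the quotient of $T(V)$ by the quantum Serre relations, which have
degrees $2-a_{ij}$ for $i\ne j$~\cite[Thm.~33.1.3]{Lu}. The automorphism $\phi_t$ and the
$R$-matrix~\eqref{R+} descend to it.

\begin{corollary}
\label{cor.KM}
Suppose that two pseudo-Anosov braids in $B_n$ have the same graded trace on $(U_q^+)^{\otimes n}$
for every symmetric generalized Cartan matrix. Then one is conjugate to the other, or to the other
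read backwards.
\end{corollary}

\begin{proof}
Fix $r$ and a monomial in $y$ of degree $N$. Consider the difference of its coefficients in the two
traces on $T(V)^{\otimes n}$, with $q_{ii}=q^2$ and $q_{ij}=q_{ji}$. This is a Laurent polynomial in
$q$, the $t_i$ and the $q_{ij}$ with $i<j$. If all $a_{ij}\le-N$ for $i\ne j$, then $U_q^+$ agrees
with $T(V)$ up to degree $N$. So the polynomial vanishes at $q_{ij}=q^{a_{ij}}$ for all such
exponents, and hence it vanishes identically. Put $q=1$. By Theorem~\ref{thm.R}(a) the traces become
the series $Z^r$, which depend on the braiding only through the products $q_{ij}q_{ji}$.
Theorem~\ref{thm.main}(b) applies.
\end{proof}

\subsection{The trefoil}

The trefoil is not hyperbolic, but it gives a simple check of the signs in Theorem~\ref{thm.R}(b).
Perturb its Seifert flow by a gradient field on the base orbifold. The closed orbits are two sinks,
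of periods $2$ and $3$ and with linking number $1$, and a positive saddle of period $6$. With
$\mathsf p_n=\sum_iy_i^n$, we get
\[
(1-\mathsf p_1)\,Z^r_{3_1,\emptyset}=1-\mathsf p_2-\mathsf p_3+\sum_{i,j}q_{ij}q_{ji}\,y_i^2y_j^3
+(\text{terms of degree at least }6).
\]
On the other side, for $\beta=\sigma_1^3$ there are two strips from $\Sigma_2$ to itself, with weights
$t$ and $-t^2$. Up to degree $3$ they give a positive saddle of degree $1$, a negative saddle of
degree $2$ unlinked from it, and a negative saddle of degree $3$. At $y=t$ both computations give
\[
Z^r_{3_1,\emptyset}=1+\mathsf p_1+(\mathsf p_1^2-\mathsf p_2)
+(\mathsf p_1^3-\mathsf p_1\mathsf p_2-\mathsf p_3)+\cdots.
\]

\end{document}
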